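# Arnold's problem on algebraically integrable bodies, without convexity

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *body* is a compact domain $K\subset\mathbb R^n$, $n\ge2$, with $C^\infty$ boundary. Put
$$V_K(\xi,t)=\operatorname{vol}\{x\in K:\xi\cdot x\ge t\},\qquad A_K=-\partial_tV_K .$$
The body is *(algebraically) integrable* if $V_K$ satisfies a nontrivial polynomial equation in $(\xi,t,V_K)$. Odd-dimensional ellipsoids are integrable (Archimedes), and plane ovals are not (Newton). Arnold's Problem 1987-14 [Ar] asks whether there are other integrable bodies.

**Previous results.**

- Vassiliev [V2] proved that there are no integrable bodies for even $n$.
- Shan [Sh], using Koldobsky–Merkurjev–Yaskin [KMY], proved that for odd $n$ the only *convex* integrable bodies are ellipsoids.
- Vassiliev [V3] proved that tubes around even-dimensional round spheres in odd dimension $n\ge5$ have finitely valued volume functions. He conjectured that they are integrable, and proposed iterated tubes as further candidates.
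- Agranovsky [Ag] conjectured that a strictly convex hypersurface whose small cap volumes are polynomial in $t$ is a quadric.

Thus the non-convex problem remained open.

**Theorem 1.** *There is an integrable body in $\mathbb R^n$ whose boundary is not a union of ellipsoids if and only if $n$ is odd and $n\ge5$. In these dimensions Vassiliev's tubes and iterated tubes are integrable. So is every thin tube around an adjoint orbit in $\mathfrak g\oplus\mathbb R^m=\mathbb R^n$, where $\mathfrak g$ is a compact Lie algebra with an invariant metric.*

The main result is a complete classification in the first dimension where new bodies occur. For $0\le b<a<1$ put
$$M_{a,b}=\{((1+a\varepsilon)u+b\varepsilon e_1,\ y): u\in S^2,\ (\varepsilon,y)\in S^2\}\subset\mathbb R^3\times\mathbb R^2 .$$
This is an embedded $S^2\times S^2$. For $b=0$ it is affinely equivalent to the boundary of Vassiliev's tube.

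**Theorem 2.** *A body in $\mathbb R^5$ is integrable if and only if each component of its boundary is an ellipsoid or a projective image of some $M_{a,b}$.*

In all odd dimensions we obtain a criterion. Its last condition is explained in §2.

**Theorem 3.** *Let $n$ be odd and let $M=\partial K$ be connected and semialgebraic. The following are equivalent.*

*(a) $K$ is integrable.*

*(b) For an open set of $\xi$, the volume of small caps is a Liouvillian function of $t$.*

*(c) For general $\xi$, $V_K$ is piecewise polynomial in $t$.*

*(d) The vanishing cycle is rationally null-homologous in a general hyperplane section of an adapted resolution of the Zariski closure of $M$.*

*In particular, integrability is preserved by projective transformations that keep $M$ bounded.*

A *Steiner surface* is the birational image of $\mathbb P^2$ in $\mathbb P^3$ under a base-point-free system of conics.

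**Theorem 4.** *A positively curved piece of an irreducible algebraic surface in $\mathbb R^3$ has algebraic small cap volumes if and only if it lies on a quadric or a Steiner surface. These volumes are then polynomial in $t$. Agranovsky's conjecture is false in every odd dimension $n\ge3$.*

We do not give an explicit list of integrable bodies for $n\ge7$.

**Method and credit.** Sahu, Seiß and Srinivasan [SSS] decide integrability in finite terms by placing an iterated integral $\eta$ in a Picard–Vessiot extension and computing $\sigma(\eta)-\eta$ for unipotent $\sigma$. They show that iterated integrals correspond exactly to *commutative* unipotent groups. In a similar spirit, we ask whether the cap volume, which is an iterated integral of a period, is Liouvillian. Its Picard–Lefschetz automorphisms are unipotent. Either two of them fail to commute and generate a Zariski dense subgroup of $SL_2$, or the volume is a polynomial.

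The semisimplicity argument and the argument at infinity in Proposition 5 are due to Shan. Section 5.1 uses Kuiper's method of top sets [Ku].

The boundary of an integrable body is semialgebraic [V2, Remark 1]. Each component $M$ is therefore real analytic, with irreducible complex Zariski closure [BCR, 8.1.8, 8.4.1]. Being compact and analytic, **$M$ contains no line segment**.

## 2. The dichotomy

From now on $n$ is odd. Let $X\subset\mathbb C^n$ be an irreducible hypersurface whose second fundamental form is generically nondegenerate, and let $X^\vee$ be its dual hypersurface. Near a nondegenerate point write $X$ as $x_n=f(x')$. A nearly tangent hyperplane $x_n-p\cdot x'=t$ determines a Lefschetz thimble $\Delta\subset X$ and a vanishing cycle $\delta=\partial\Delta$. The *cap function*
$$v(p,t)=\int_\Delta (t-f+p\cdot x')\,dx'$$
is holomorphic across the critical value of $t$. At a real convex point it is the volume of the cap.

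We use the standard dictionary with stationary phase. The termwise Laplace transform of the Taylor series of $\int_\Delta (t-f+p\cdot x')^j\omega/j!$ at the critical value is the stationary phase series of $\lambda^{-j-1}\int e^{-\lambda(f-p\cdot x')}\omega$. In particular:

**(S)** Each Taylor coefficient of $v$ is $(\det f'')^{-1/2}$ times a universal polynomial in $1/\det f''$ and the derivatives of $f$ at the critical point. The first nonzero coefficient is a constant multiple of $(\det f'')^{-1/2}$.

Call $X$ *exact* if $v$ is a polynomial in $t$. This property is affinely invariant. By (S), it then holds at all nondegenerate points of smooth branches of $X$, with one bound on the degree, and $v$ is algebraic in $(p,t)$.

Let $\omega$ be a rational $(n-1)$-form on $X$ depending polynomially on $(p,t)$, for instance the integrand of $v$. A resolution $\pi:\tilde X\to\bar X\subset\mathbb P^n$ is *adapted* if a simple normal crossing divisor $B$ contains the preimage of the hyperplane at infinity and the poles of $\omega$. Let $Y$ be the preimage of a general hyperplane.

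**Proposition 5.** *Fix an adapted resolution.*

*(i) If $\delta\ne0$ in $H_{n-2}(Y,\mathbb Q)$ and $I=\int_\Delta\omega\not\equiv0$, then $I(p,\cdot)$ is not Liouvillian for general $p$.*

*(ii) If $\delta=0$ in $H_{n-2}(Y,\mathbb Q)$, then $X$ is exact.*

*Proof.* (i) Stratify the union of $B$ and the exceptional set, compatibly with $B$, so that each stratum maps submersively onto a smooth variety of dimension less than $n-1$. By biduality, none of these varieties has $X^\vee$ in its dual. So a general tangent hyperplane cuts out a section that has one ordinary double point and is transverse to $B$. The Picard–Lefschetz formula [V1] gives its local monodromy on $H_{n-1}(\tilde X\setminus B,Y\setminus B)$:
$$Tc=c\pm\langle\partial c,\delta\rangle\Delta .$$
On $H_{n-2}(Y)$ it is $c\mapsto c\pm\langle c,\delta\rangle\delta$. The pairing is skew.

The monodromy representation on $H_{n-2}(Y,\mathbb Q)$ is semisimple [D1, 4.2.6]. Let $L$ be the span of the orbit of $\delta$, and let $L'$ be an invariant complement. If $\langle L,\delta\rangle=0$, Poincaré duality gives $c\in L'$ with $\langle c,\delta\rangle\neq0$. Then $0\ne Tc-c\in L\cap L'$, which is impossible. Hence $\langle g\delta,\delta\rangle\ne0$ for some monodromy element $g$.

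Put $\Delta'=g\Delta$ and $T'=gTg^{-1}$. Then $T$ and $T'$ act on the span of $\Delta,\Delta'$ as opposite nontrivial unipotent matrices. They generate a Zariski dense subgroup of $SL_2$.

Over a Zariski open set of $p$, the punctured $t$-lines form a fibration. The monodromy group in $t$ is therefore normal in the full monodromy group. It contains $T$, hence $T'$. Integration of $\omega$ is equivariant and nonzero on the irreducible span of $\Delta,\Delta'$, so it is injective there.

Thus the Galois group of the minimal Picard–Fuchs equation of $I(p,\cdot)$ has $SL_2$ as a subquotient. If $I(p,\cdot)$ were Liouvillian, all its branches would be Liouvillian, and the identity component of this group would be solvable [PS, §1.5].

(ii) Now let $B$ be only the preimage of infinity. For general $p$, write the sections as $Y_t=\{s_1=ts_0\}$, where $s_0$ vanishes exactly on $B$. By Bertini, $\{s_1=0\}$ is transverse to all strata of $B$. Hence, for every $t\in\mathbb C$, the section $Y_t$ is smooth and transverse to $B$ along the fixed set $B\cap\{s_1=0\}$. Near this set the family of pairs is topologically trivial over each disc $|t|\le R$.

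Since $\delta$ bounds in $Y_t$, excision represents its class in $Y_t\setminus B$ by a rational cycle arbitrarily close to $B$. This cycle can be transported over the whole disc. So the period $\partial_t^2v=\int_\delta dx'/d(f-p\cdot x')$ is entire in $t$. Periods have moderate growth [D2], so it is a polynomial. Its degree is bounded in $p$ by Baire's theorem and analyticity. ∎

**Proposition 6.** *An exact surface in $\mathbb C^3$ is ruled by lines or is a Steiner surface.*

*Proof.* By Proposition 5(i), $\delta=0$ in the general section $Y$. Let $H$ be the hyperplane class, and let $\omega\in H^0(K_{\tilde X}+H)$. The residue of $\omega$ along $Y$ is holomorphic, so its period over $\delta$ is zero. As the plane tends to a general tangent plane, this period tends to a nonzero multiple of the value of $\omega$ at the point of tangency. Thus $H^0(K_{\tilde X}+H)=0$. It follows that $p_g=0$, and the adjunction sequence gives $g(Y)\le q(\tilde X)$.

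The rest is classical. If $q=0$, then $Y$ is rational and $h^0(H)=H^2+2$. So $\bar X$ is a finite birational projection of a surface of minimal degree. By Del Pezzo's theorem, that surface is a scroll or the Veronese surface.

If $q>0$, the Albanese map has connected fibres and its image is a curve $C$ of genus $q$, because $p_g=0$. By Lefschetz's theorem [FL, 1.1], $\pi_1(Y)\to\pi_1(C)$ is onto. Since $g(Y)\le q$, the map $Y\to C$ is unramified, and hence has degree one. So the Albanese fibres map to lines. ∎

**Proof of Theorem 4.** Algebraic cap volumes imply exactness by Proposition 5. Suppose the surface is ruled. The line through a general real point of positive curvature is not real, so its conjugate is a second line through that point. A doubly ruled surface is a quadric. Conversely, quadrics and Steiner surfaces have rational sections, so Proposition 5(ii) applies.

For the last claim take the strictly convex hypersurface $\sum\sqrt{x_i}=1$, $x_i>0$, which is not a quadric for $n\ge3$. Put $x_i=w_i^2$ with $\sum w_i=1$. The phase is quadratic in $w$, and $dx'$ is polynomial in $w$. So the stationary phase series terminates. ∎

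## 3. Closed hypersurfaces

For general $\xi$, the function $\xi\cdot x$ is Morse on $\partial K$ with distinct critical values $h_j(\xi)$. Away from these values $V_K$ is analytic in $t$. Its behaviour at $h_j$ is standard [V1, Ch. III]:

- At even index, the analytic continuations from the two sides differ by $\pm v$.
- At odd index, $V_K$ is an analytic function plus a nonzero multiple of $v\log|t-h_j|$.

**Proof of Theorem 3.** Each of (a) and (c) implies (b), and (b) implies (d) by Proposition 5(i).

Assume (d), so that $X$ is exact. Decrease $t$ from $+\infty$. Until the first critical value of odd index, $V_K$ is piecewise polynomial. This is incompatible with the logarithm there. So all indices are even, and $V_K$ is everywhere a signed sum of boundedly many cap functions. This gives (a) and (c).

For projective invariance, apply (d) to a resolution adapted to both hyperplanes at infinity. ∎

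Suppose that a body with disconnected boundary is integrable. The jump of $V_K$ at the highest point of each component is then algebraic, so each component is exact and bounds an integrable body. The converse follows by taking signed sums. **We may therefore assume that $M=\partial K$ is connected.**

**Proposition 7.** *Let $K$ be integrable, and let $N=\chi(M)$.*

1. *All nondegenerate critical points of linear functions on $M$ have even index.*
2. *The equation of $X^\vee$ is $P(\xi,t)=\prod_{j=1}^N(t-h_j(\xi))$. Thus $P(\xi,\cdot)$ has only real roots for real $\xi$, and general real points of $X$ lie on $M$.*
3. *We have*
$$A_K=\sum_jA_j(\xi,t)\mathbf 1_{t<h_j},\qquad \widehat{\mathbf 1_K}(\xi)=\sum_ja_j(\xi)e^{ih_j(\xi)}.\tag{1}$$
*Here $A_j$ is a polynomial in $t$, and $a_j$ is a finite sum of homogeneous terms. The coefficients and terms are values at $(\xi,h_j)$ of rational functions on $\{P=0\}$.*
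4. *In any real affine coordinates, $\det f''$ is the square of a real rational function on $X$.*

*Proof.* We proved part 1 above, and it shows that there are $N$ critical points. We also proved the first formula in (1), with algebraic coefficients. Integration by parts gives the second.

The function $\widehat{\mathbf 1_K}(\xi)=\int_Ke^{i\xi\cdot x}dx$ is entire. Continue (1) along a loop of complex $\xi$ and restrict it to the line $\lambda\xi$. The functions $\lambda^{-k}e^{i\lambda h}$ are linearly independent, so the continuation permutes the pairs $(h_j,a_j)$. Since $X^\vee$ is irreducible, the $h_j$ are all the roots of its equation. The terms of $a_j$ are algebraic and single-valued on $\{P=0\}$, hence rational. They determine the coefficients of $A_j$.

The exponential type of $\widehat{\mathbf 1_K}$ gives $|h_j(\xi)|\le C|\xi|$ for complex $\xi$. So the symmetric functions of the $h_j$ are polynomials. This proves parts 2 and 3. Part 4 follows from part 3 and (S), because $\det f''>0$ at general points of $M$ by part 1. ∎

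If $M$ is convex, then $N=2$, so $M$ is an ellipsoid. This recovers Shan's theorem. If $n=3$, there are no critical points of index one, so again $N=2$. Together with [V2], this proves the "only if" part of Theorem 1. For $n=3$ and connected boundary, one can also combine [Sh] with Vassiliev's theorem on the parity of indices [V1].

## 4. Examples

By Theorem 3 and (1), a semialgebraic body with connected boundary is integrable exactly when it has the following property.

**(F)** Near a general $\xi$, its Fourier transform is a finite sum of terms $ae^{ih}$. Here $a$ and $h$ are analytic, $h$ is real and homogeneous of degree one, and $a$ is homogeneous of integer degree.

Indeed, (F) implies that a high $t$-derivative of $A_K$ has finite support. Sums of this form are preserved by differentiation, so they also describe polynomial densities on $K$.

**Tubes.** Let $K_0\subset\{(r,y):r>0\}$ be integrable, and let $k\ge3$ be odd. Put $K=\{(x,y):x\in\mathbb R^k,\ (|x|,y)\in K_0\}$. There are polynomials $p_\pm$ such that
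$$r^{k-1}\int_{S^{k-1}}e^{ir\alpha\cdot u}du=\sum_\pm p_\pm(r,|\alpha|^{-1})e^{\pm ir|\alpha|}.$$
So $\widehat{\mathbf 1_K}(\alpha,\gamma)$ is a combination of powers of $|\alpha|^{-1}$ times derivatives of $\widehat{\mathbf 1_{K_0}}$ at $(\pm|\alpha|,\gamma)$. Thus $K$ has (F). Taking a ball for $K_0$ proves Vassiliev's conjecture. Repeating the construction gives the iterated tubes.

**Adjoint orbits.** Let $\mathfrak t$ be a Cartan subalgebra and $\varpi$ the product of the positive roots. For invariant $F$ and $\xi\in\mathfrak t$, Harish-Chandra's formula [HC] reads
$$\varpi(\xi)\hat F(\xi)=c\int_{\mathfrak t}\varpi(x)F(x)e^{i\xi\cdot x}dx .$$
A thin tube meets $\mathfrak t\oplus\mathbb R^m$ in disjoint balls centred on a Weyl orbit. Their dimension is odd, because $\dim\mathfrak t\equiv\dim\mathfrak g \pmod 2$. The map from regular elements to the Weyl chamber is analytic and homogeneous, so the tube has (F). This completes the proof of Theorem 1.

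**The hypersurfaces $M_{a,b}$.** The formula defining $M_{a,b}$ embeds $S^2\times B^3$, with Jacobian $(1+a\varepsilon)^2(a+bu_1)>0$. In the Fourier transform at $(\alpha,\gamma)$, first integrate over $u$. This gives a sum of terms $e^{\pm i(1+a\varepsilon)|\alpha|}$, multiplied by polynomials in $\varepsilon$ and homogeneous functions of $\alpha$. What remains are Fourier transforms of polynomial densities on $B^3$, evaluated at $(b\alpha_1\pm a|\alpha|,\gamma)$. So (F) holds. With Theorem 3, this proves the "if" part of Theorem 2.

## 5. Classification in dimension five

Let $M\subset\mathbb R^5$ be connected, bound an integrable body $K$, and not be an ellipsoid. Then $M$ is not convex. Let $h$ be its support function.

### 5.1. A curve of supporting hyperplanes touches $M$ along ellipsoids

A *top set* of a compact set is its intersection with a supporting hyperplane. Consider the following property.

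**(∗)** Every nonempty intersection with a closed half-space is connected and has no rational cohomology in odd degrees.

The hypersurface $M$ has (∗). For general half-spaces this follows from Proposition 7(1) and Morse theory. For the others it follows from continuity of Čech cohomology. Top sets inherit (∗): if $\ell\le0$ on $T$, then $T\cap\{\ell=0,\ell'\ge0\}$ is the decreasing intersection of the sets $T\cap\{\ell'+k\ell\ge0\}$.

Take an iterated top set $T$ that is minimal among those with more than one point. Let $d\le4$ be the dimension of its convex hull. Its proper top sets are points, so it contains the relative boundary of that hull. It is not the whole hull, since it contains no segment. Hence it retracts onto $S^{d-1}$, and (∗) forces $d=3$. So every iterated top set other than a point spans at least three dimensions.

Let $T_\xi$ be the top set of $M$ with outer unit normal $\xi$, and put $F_\xi=\operatorname{conv}T_\xi$. These faces are pairwise disjoint. Otherwise an extreme point of an intersection would be a point of $M$ with two outer normals.

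Suppose that only finitely many $F_\xi$ are not points. The rest of $\partial\operatorname{conv}M$ lies in $M$. Taking closures, $M$ contains each three-dimensional face and the relative boundary of each four-dimensional face. The first is impossible because $M$ contains no segment. The second would give $H^3(T_\xi)\neq0$. So all faces are points and $M$ is convex, a contradiction.

By semialgebraicity there is therefore a regular analytic arc $\xi(s)$ of normals whose faces are not points, with $h(\xi(s))$ analytic. Put
$$g_s(x)=h(\xi(s))-\xi(s)\cdot x,$$
and denote $s$-derivatives by dots. Since $g_s\ge0$ on $M$, the face $F=F_{\xi(s)}$ lies in $\{g_s=\dot g_s=0\}$. So $\dim F=3$, and $T=T_{\xi(s)}$ contains $\partial F$.

At $x\in T$ some ball of radius $r>0$ touches $M$ from inside $K$. This gives $g_{s'}(x)\ge r(1-\xi(s')\cdot\xi(s))$. Hence
$$\ddot g_s>0\quad\text{on }F.\tag{2}$$

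We claim that $\dim(T\setminus\partial F)\le1$. Otherwise $T$ has a two-dimensional stratum in the interior of $F$. This stratum contains no segments, so its curvature is not identically zero. Some general linear function $\ell$ then has a nondegenerate critical point on it, with value $c$. A local extremum would be an isolated point of a half-space section of $T$, contrary to (∗). A saddle would give $H^1(T_{\ell\ge c-\epsilon},T_{\ell\ge c+\epsilon})\ne0$ by stratified Morse theory [GM], again contrary to (∗).

It follows that $b_2(T)=1$ and $\chi(T)=2$. Perturb $\xi(s)$ generically. All indices are even, so exactly $\chi(T)=2$ critical values stay near $h(\xi(s))$. By Proposition 7(2), $h(\xi(s))$ is a double root of $P$.

The two largest roots nearby are therefore $\mu\pm\sqrt\nu$, with $\mu,\nu$ analytic and $\nu\ge0$. The directional derivative of $h$ at $\xi(s)$ is the support function of $F$, and it equals $d\mu+\sqrt{\nu''/2}$. So $F$ is a solid ellipsoid, and $\nu''$ has rank three. Put $Q=\partial F$.

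Thus along the arc $Z$ of hyperplanes $\{g_s=0\}$, the variety $X^\vee$ is transversally a nondegenerate quadratic cone. Let $\beta:\Lambda\to X^\vee$ be its local complex blow-up along $Z$. The manifold $\Lambda$ is smooth, and the exceptional divisor $E$ is a bundle of quadrics. The Gauss map of $X^\vee$ lifts to a holomorphic map $\kappa:\Lambda\to\bar X$. It identifies the fibre of $E$ with the projective complexification $Q_{\mathbb C}$ of $Q$.

By Proposition 7(2), $\kappa$ maps real points into $M$. On these points $\beta$ is $\kappa$ followed by the Gauss map of $M$. Along $Q$ we have $\ker d\beta=TQ$, and $\kappa$ embeds $Q$. So $\kappa$ is a diffeomorphism near $Q$. Consequently $T=Q$, and the second fundamental form of $M$ has rank two on $Q$ and is nondegenerate nearby off $E$.

### 5.2. The arc $Z$ is planar

The functions $g_s,\dot g_s,\ddot g_s$ are independent by (2). Suppose that $\dddot g_s$ is independent of them for some $s$, and fix that $s$. By (2),
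$$\Gamma=Q_{\mathbb C}\cap\{\ddot g_s=0\}$$
is a smooth conic, invariant under conjugation. The function $\dddot g_s$ does not vanish identically on it. By projective invariance we may assume that $\Gamma$ is not at infinity.

Call a function *real* if it commutes with conjugation. We use the following fact twice.

**(R)** If real meromorphic functions on a connected complex manifold with conjugation satisfy $f_1^2+f_2^2=0$, then both vanish.

Indeed, one of $f_1\pm if_2$ vanishes identically, and conjugation gives the other.

**A generating function.** Take general real affine coordinates $(u,x,y)\in\mathbb R^2\times\mathbb R^2\times\mathbb R$. Write tangent hyperplanes as $y=p\cdot u+\eta\cdot x+k$. Rescale $g_s$ to be $p(s)\cdot u+\eta(s)\cdot x+k(s)-y$. Arrange that $\eta(s)=0$ and $\dot\eta(s)=(0,1)$ at the fixed $s$.

We work near $\Gamma^\circ$, the complement in $\Gamma$ of a suitable finite set invariant under conjugation. There $(u,\eta)$ are local coordinates on $\Lambda$. Put $\varphi=y-\eta\cdot x$ and $\Phi=\varphi_{\eta\eta}$. Then $d\varphi=p\cdot du-x\cdot d\eta$. If $X$ is the graph $y=f(u,x)$, the chain rule gives
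$$\det f''\,\det\Phi=\det\varphi_{uu}.$$

The divisor $E$ has a real equation $e(\eta)=0$, and on it $\varphi(u,\eta(s))=p(s)\cdot u+k(s)$. So $\varphi_{uu}=e\Psi$ for a holomorphic matrix $\Psi$. On $Q_{\mathbb C}$, the matrix $\Psi$ is a nonzero real constant multiple of the Hessian of the graph function $x_1(u)$ of $Q$.

For an ellipsoid $G(u,x_1)=0$, this Hessian has determinant $c\,G_{x_1}^{-4}$ with $c>0$. Thus $\det\Psi$ has a nonvanishing real square root on $\Gamma^\circ$, and hence near $\Gamma^\circ$. By Proposition 7(4),
$$\det\Phi=R^2\quad\text{with $R$ real and holomorphic.}\tag{3}$$

Differentiating $\varphi(u,\eta(s))$ twice and three times gives, on $Q_{\mathbb C}$,
$$\Phi_{22}=\ddot g_s,\qquad \partial_{\eta_2}^3\varphi+3\Phi(\dot\eta,\ddot\eta)=\dddot g_s.\tag{4}$$
So $D=\{\Phi_{22}=0\}$ is a smooth connected hypersurface along $\Gamma^\circ$. On $D$ we have $R^2+\Phi_{12}^2=0$, so $R=\Phi_{12}=0$ there by (R). Then $\Phi_{11}\Phi_{22}=R^2+\Phi_{12}^2$ is divisible by $\Phi_{22}^2$. Hence $\Phi=0$ on $D$.

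By (4), $\partial_{\eta_2}^3\varphi\ne0$ on $\Gamma^\circ$. So $D$ has an equation $\sigma:=\eta_2-\psi(u,\eta_1)=0$, and
$$\varphi=C_0(u)+C_1(u)\eta_1+C_2(u)\eta_2+\sigma^3U(u,\eta_1)+O(\sigma^4),\qquad U\ne0 .$$
Let primes on $U,\psi,J$ denote $\eta_1$-derivatives. Direct calculation gives $\det\Phi=-18U^2\psi''\sigma^3+O(\sigma^4)$. So (3) forces $\psi''=0$, and then
$$\det\Phi=J\sigma^4+O(\sigma^5),\qquad J=6UU''-9U'^2 .$$
Thus $J=(R/\sigma^2)^2$ on $\Gamma^\circ$.

Moreover, $J\not\equiv0$ on $\Gamma^\circ$. To see this, let $H=\{g_s=0\}\cong\mathbb P^4$. Up to a unit, $\det\Phi$ restricted to $Q_{\mathbb C}$ is the determinant of the map $N_{Q_{\mathbb C}/\Lambda}\to N_{Q_{\mathbb C}/H}$ induced by $d\kappa$. These bundles have determinants $\mathcal O(-1)$ and $\mathcal O(3)$. So the determinant is a section of $\mathcal O(4)$. It is nonzero at real points, and therefore vanishes to order at most four along $\Gamma$.

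**Degeneration to a surface.** Fix a general point of $\Gamma^\circ$. Complex affine changes that preserve $U$ allow us to assume that $u=0$ at this point, that $\psi(0,\cdot)=0$, and that $C_i=O(u^2)$. Since $\varphi_{uu}=e\Psi$, we have $C_0=O(u^3)$, and the quadratic part $q$ of $C_1$ is nondegenerate. As $\epsilon\to0$,
$$\epsilon^{-6}\varphi(\epsilon^3u,\eta_1,\epsilon^2\eta_2)\longrightarrow \eta_1q(u)+\eta_2^3U(0,\eta_1).$$
The left side generates an affine image of $X$. Near $u=0$, $\eta_2=1$ and small $\eta_1\neq0$, the limit generates the nondegenerate hypersurface
$$\{(u,x_1-q(u),x_2,y):(x,y)\in\Sigma\}.$$
Here $\Sigma$ is the algebraic surface dual to the graph of $\eta_2^3U(0,\eta_1)$.

By (S) and the uniform degree bound, the limit hypersurface is exact. Its stationary phase integral is a Gaussian integral in $u$ times the integral for $\Sigma$. So $\Sigma$ is exact.

The surface $\Sigma$ is invariant under the $\mathbb C^*$-action with weights $(3,2,3)$ on $(x_1,x_2,y)$. Suppose that it is a Steiner surface. The action lifts to the normalization $\mathbb P^2$, with weights $w_1\le w_2\le w_3$. The four defining conics have weights $c,c+2,c+3,c+3$. Freeness from base points gives $c=2w_1$ and $c+3=2w_3$. The repeated top weight forces $w_2=w_3$. The only intermediate weight is then $c+3/2$, a contradiction.

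By Proposition 6, $\Sigma$ is ruled, and hence so is its dual. Thus $\eta_2^3U$ is affine along some line through a general point of the $\eta$-plane. This line is not of the form $\eta_1=\text{const}$. So $U(0,\cdot)=\ell_1/\ell_2^3$, where $\ell_1,\ell_2$ are affine functions of $\eta_1$. Then $J=-9(\ell_1'\ell_2-\ell_1\ell_2')^2/\ell_2^8$, which implies
$$J=-9\Big(U'-\frac{UJ'}{4J}\Big)^2 .$$
This identity holds at a general point of $\Gamma^\circ$, and the expression in parentheses is real. Since also $J=(R/\sigma^2)^2\not\equiv0$, this contradicts (R).

Hence the functions $g_s$ span a three-dimensional space.

### 5.3. The slices of $M$ are ellipsoids

For $s_1\ne s_2$, the function $g_{s_1}+g_{s_2}$ is positive on $\operatorname{conv}M$, because distinct faces are disjoint. Send its zero set to infinity. In suitable coordinates $(x,y)\in\mathbb R^3\times\mathbb R^2$, all $g_s$ now depend only on $y$. Write $\xi=(\alpha,\gamma)$.

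Let $Q$ be centred at the origin, and let its supporting hyperplane be $y_2=0$, with outer normal $(0,\gamma_0)$. By (2), the projection of $\operatorname{conv}M$ to the $y$-plane is locally $\{\vartheta\ge0\}$, where $\vartheta=y_2-k(y_1)$ is analytic.

Near $Q$, the hypersurface $M$ is a graph $y_2=f(x,y_1)$. The function $f-k\ge0$ vanishes on $E$. Its Hessian is nonzero on $Q$, since $f''$ has rank two there. Hence $\vartheta=\varepsilon^2$ on $M$, where $\varepsilon$ is analytic and $d_x\varepsilon\ne0$.

The level sets of $\theta=(y_1,\varepsilon)$ are thus strictly convex analytic surfaces $S_\theta\subset\mathbb R^3$ close to $Q$. They are nested as $\varepsilon$ varies. The slice $K_y$ is the shell between $S_{y_1,\varepsilon}$ and $S_{y_1,-\varepsilon}$.

Fix $\alpha\in S^2$ and put $G(\tau,y)=A_{K_y}(\alpha,\tau)$. Near the origin,
$$G=\sqrt{\vartheta_+}\;w(\alpha,\tau,y),$$
with $w$ analytic. The Radon transform of $G$ in $\mathbb R^3$ is $\mathcal RG(\lambda,\gamma,t)=A_K((\lambda\alpha,\gamma),t)$. Near $(0,\gamma_0,0)$ it equals $\sum_\pm A_\pm\mathbf 1_{t<h_\pm}$, where
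$$h_\pm=\mu\pm\lambda\sqrt{\nu/\lambda^2}$$
are analytic in $(\lambda,\gamma)$.

By Proposition 7(3) and (S), the coefficients of $A_\pm$ are meromorphic, and near $Q$ their poles lie on $E$. So $\lambda^dA_\pm$ is analytic for some $d$ independent of $\alpha$. Hence the wave front set of $\mathcal R(\partial_\tau^dG)=\lambda^d\partial_t^d\mathcal RG$ is locally contained in the conormals of the two sheets $t=h_\pm$.

For a compactly supported distribution, $(z,\zeta)$ is in its wave front set exactly when $dt-z\cdot d\zeta$, at $(\zeta,\zeta\cdot z)$, is in that of its Radon transform [GS, Ch. VI]. The two conormals correspond to the points $z=\nabla h_\pm$, which are the ends of the projection of $Q$. So $(0,d\vartheta)$ is not in the wave front set of $\sqrt{\vartheta_+}\,\partial_\tau^dw$. As $w$ is analytic, this forces $\partial_\tau^dw=0$.

For a smooth convex body $L\subset\mathbb R^3$ with the origin in its interior, and $m\geq1$, the Ryabogin–Yaskin formula [KMY, §2] states that
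$$\partial_\tau^{m+2}A_L(\alpha,0)=c_m\big(\|x\|_L^m+(-\|-x\|_L)^m\big)^\wedge(\alpha),\qquad c_m\ne0 .$$
Let $\rho_1=\|x\|_L$ and $\rho_2=-\|-x\|_L$ for the outer body of the shell. Define $\rho_3,\rho_4$ in the same way for the inner body. These four numbers are distinct and nonzero for $x\neq0$. For large $m$, the Fourier transform of
$$s_m=\rho_1^m+\rho_2^m-\rho_3^m-\rho_4^m$$
is supported at the origin. So $s_m$ is a polynomial.

The minimal recurrence of $(s_m)$ then has coefficients in $\mathbb R(x)$, so the $\rho_i$ are algebraic. Geometric sequences are linearly independent, so the Galois group preserves the pairs $\{\rho_1,\rho_2\}$ and $\{\rho_3,\rho_4\}$. Solving a Vandermonde system for $\rho_i^m$ in terms of $s_m,\dots,s_{m+3}$ puts all high powers of $\rho_i$ in one finite $\mathbb R[x]$-module. Hence $\rho_i$ is integral over $\mathbb R[x]$.

It follows that $\rho_1+\rho_2$ and $\rho_1\rho_2$ are polynomials, homogeneous of degrees one and two. The outer surface $\rho_1=1$ therefore lies on the quadric $(1-\rho_1)(1-\rho_2)=0$. The same argument applies to the inner surface. So every $S_\theta$ is an ellipsoid. Write its support function as
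$$\phi_\theta(\alpha)=\alpha\cdot c(\theta)+\sqrt{q_\theta(\alpha)}.$$

### 5.4. The family of slices is a sphere

Fix a general real $\alpha$. Let $\phi(y)$ be the support value of the outer ellipsoid over $y$. For large $\gamma$ with direction near $\gamma_0$,
$$h(\alpha,\gamma)=\max_y\,(\phi(y)+\gamma\cdot y).$$
The maximum is nondegenerate, because the corresponding point of $M$ is near $Q$ and off $E$. Let $W\subset\mathbb C^3$ be the Zariski closure of the positively curved graph $t=h(\alpha,\gamma)$.

**The surface $W$ is exact.** The highest point of a three-dimensional ellipsoid contributes exactly two terms, $(m_2\lambda^{-2}+m_3\lambda^{-3})e^{i\lambda\phi}$ with $m_2\neq0$, to its Fourier transform at $\lambda\alpha$. By Fubini, the term $a(\lambda\alpha,\lambda\gamma)e^{i\lambda h}$ of (1) is the stationary phase series of
$$\int\big(m_2(y)\lambda^{-2}+m_3(y)\lambda^{-3}\big)e^{i\lambda(\phi(y)+\gamma\cdot y)}dy.$$
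Insert cutoffs and apply Fourier inversion. This shows that the stationary phase series of
$$\Big(\frac\lambda{2\pi}\Big)^2\int a(\lambda\alpha,\lambda\gamma)e^{i\lambda(h-\gamma\cdot y)}d\gamma$$
consists of those two terms.

The amplitude $a$ is a polynomial in $1/\lambda$ whose coefficients are rational on $W$. By the dictionary of §2, a thimble integral on $W$ of a finite sum $\sum_j(\tau-h+\gamma\cdot y)^j\omega_j$, with rational forms $\omega_j$, is a nonzero polynomial in $\tau$. So $W$ is exact by Proposition 5.

**The surface $W$ is a quadric.** By Theorem 4 it suffices to exclude a Steiner surface. The equation of $W$ divides $P(\lambda\alpha,\gamma,t)$. So it is monic in $t$ and has only real roots for real $(\lambda,\gamma)$.

If $W$ were a Steiner surface, its normalization would be $\mathbb P^2$ with the standard real structure, since $W$ has smooth real points. The projection to $(\lambda:\gamma)$ would be given by three real quadratic forms $B_1,B_2,B_3$ without common zeros. The general real fibres of this finite map would consist of real points. By continuity, so would all its real fibres.

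Choose a real zero $z\ne0$ of the cubic $\det(B_1z,B_2z,B_3z)$, and a real $z'\ne0$ with all $B_i(z,z')=0$. These vectors are independent, because the forms have no common zero. Then $z+iz'$ is a non-real point with real image, a contradiction.

Thus $h(\alpha,\gamma)$ is a linear form plus the square root of a positive definite quadratic form in $(1,\gamma)$. So the graph of $\phi$ lies on an ellipsoid. By analyticity, so does the whole immersed surface $\theta\mapsto(y(\theta),\phi_\theta(\alpha))$.

The projection of this surface folds along $\vartheta=0$, so that arc lies on an ellipse. Normalize $y$ and $\varepsilon$ so that $\varepsilon^2+|y|^2=1$, and regard $\theta=(\varepsilon,y)$ as a point of $S^2$. Then $\phi_\theta(\alpha)$ is an affine function of $\theta$. This holds for general $\alpha$, and hence for all $\alpha$.

### 5.5. The normal form

Taking odd and even parts in $\alpha$ shows that $c(\theta)$ and $\sqrt{q_\theta(\alpha)}$ are affine in $\theta$. So the functions $\sqrt{q_\theta}$ span a finite-dimensional space. Square roots of pairwise nonproportional nondegenerate ternary quadratic forms are linearly independent. By continuity, all the $q_\theta$ are therefore proportional.

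After an affine change of coordinates, $S_\theta$ is a round sphere with centre $c_1\varepsilon$ and radius $r=r_0(y)+r_1\varepsilon$, where $r_0$ is affine. Nesting gives $|c_1|<|r_1|$.

The map
$$(u,\theta)\mapsto(c_1\varepsilon+r(\theta)u,\ y)$$
sends all of $S^2\times S^2$ into $X(\mathbb R)$, with Zariski dense image. By Proposition 7(2) and continuity, its image lies in $M$.

The function $r$ has no zero on $S^2$. Otherwise, since $r_1\ne0$ and $r_0\not\equiv0$, it would have a zero with $\varepsilon\neq0$. The image has a quadratic cone point there, which is impossible in the smooth hypersurface $M$.

So $r>0$ on $S^2$, and $r_0>0$ on the closed unit disc. Send $\{r_0=0\}$ to infinity, using a Lorentz transformation of $(1,y)$ that preserves the disc. After scaling and rotating $x$, and changing the sign of $\varepsilon$ if necessary, we have $r=1+a\varepsilon$ and $c_1=be_1$, with $0\le b<a<1$.

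Thus $M$ contains the closed hypersurface $M_{a,b}$. Since $M$ is connected, $M=M_{a,b}$. This proves Theorem 2. ∎
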